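\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newenvironment{myproof}{\noindent {\it Proof} }{\hfill$\Box$\bigskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assertion}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}

\newcommand{\zi}{Z_{\infty}}
\newcommand{\mmp}{\mathbb{P}}
\newcommand{\me}{\mathbb{E}}
\newcommand{\mr}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On densities and supports of perpetuities with a typical discount factor and arbitrary payments}
\author{Claude}
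\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
\noindent{\footnotesize\textbf{SUMMARY.} We consider perpetuities with a constant discount factor $c$ and finitely many possible payments. Outside a single Lebesgue null set of values of $c$, the following holds for every payment law. If the largest atom of the $n$th partial sum is exponentially smaller than $c^n$, then the perpetuity has a H\"older continuous density. If it is exponentially larger, there is no bounded density. Apart from a zero-dimensional set of discount factors, the exceptional parameters form a set of Hausdorff dimension at most one, however many parameters there are. We deduce that, for almost all values of finitely many discount factors and all payments, the support either has dimension less than one or is the closure of its interior.}
\end{quote}

\section{Introduction and results}

Let $(M_1,Q_1),(M_2,Q_2),\ldots$ be independent copies of a random vector $(M,Q)$ which takes finitely many values and satisfies $0<|M|<1$. The sums
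$$Z_n\ =\ \sum_{k=1}^n M_1\cdots M_{k-1}Q_k$$
converge to the perpetuity $\zi$, the present value of the payments $Q_k$ under the discount factors $M_k$. In fractal geometry, the law of $\zi$ is called a self-similar measure and its support a self-similar set. The law is degenerate, absolutely continuous, or continuous and singular. Alsmeyer, Iksanov and R\"osler \cite{AIR} proved this for general perpetuities with $M\neq0$. They asked for criteria that distinguish the types, and stressed that none was known even for constant $M$.

Until Theorem \ref{support} we assume that $M=c\in(0,1)$ and that $Q$ is nondegenerate. Outside a zero-dimensional set of values of $c$, the type is now known in all but a critical case. This follows by combining the recent dimension formula of \cite{KK1,OAI} with Shmerkin's convolution argument \cite{Sh14}. These results do not tell whether the density is continuous or bounded, nor whether the support contains an interval. We address these questions here.

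The natural obstruction to a bounded density is measured by
\begin{equation}\label{defs}
s(c,Q)\ =\ \lim_{n\to\infty}\frac{\log\max_x\mmp\{Z_n=x\}}{n\log c}.
\end{equation}
The largest atom is supermultiplicative in $n$, so the limit exists and equals the infimum. If different strings of $n$ payments always give different values of $Z_n$, one says that there are no exact overlaps, and then $s(c,Q)=\log\max_x\mmp\{Q=x\}/\log c$. Since $|\zi-Z_n|=O(c^n)$, there is no bounded density when $s(c,Q)<1$. Our first result is a converse which holds for all $Q$ at once.

\begin{theorem}\label{main}
There is a Lebesgue null set $\cE\subset(0,1)$ such that, for every $c\notin\cE$ and every finitely supported $Q$ with $s(c,Q)>1$, the law of $\zi$ has a H\"older continuous density.

More precisely, let $s_0>1$. The set of those $c$ for which the conclusion fails for at least one $Q$ with $s(c,Q)\ge s_0$ has Hausdorff dimension at most $(2-s_0)^+$.
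\end{theorem}

No separation or transversality is assumed, and $Q$ may be chosen in dependence on $c$. The set $\cE$ cannot be empty, see Example \ref{nonempty}.

For symmetric two-point $Q$, Solomyak \cite{Sol} obtained an $L^2$ density for almost all $c>1/2$. Shmerkin \cite{Sh19} obtained a density in every $L^q$, $q<\infty$, outside a zero-dimensional set. In both papers continuity comes from convolving two $L^2$ densities, which requires $s(c,Q)>2$. For algebraic $c$, Kittle and Kogler \cite{KK2} found continuous densities when $c$ is close enough to one in terms of its degree and Mahler measure. Cheng, Fang, Ma and Zhang \cite{CFMZ} determined the finite integrability exponents for two-point $Q$ and algebraic $c$ outside the Salem case, leaving boundedness open.

Theorem \ref{main} does not follow from a statement about almost all pairs $(c,Q)$. We shall show that the exceptional pairs are so few that even their projection on the $c$-axis is null. After an affine change, $Q$ takes values $q_1=0,q_2=1,q_3,\ldots,q_N$ with positive weights $p_1,\ldots,p_N$. Put
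$$t\ =\ (c,q_3,\ldots,q_N)\in\mr^D,\qquad D=N-1.$$

\begin{theorem}\label{joint}
There is a set $\cE_0\subset(0,1)$ of Hausdorff dimension zero with the following property. Let $N\ge2$ and $s_0>1$. Let $\Theta$ be the set of all $t$ with $c\notin\cE_0$ such that, for some choice of weights, $s(c,Q)\ge s_0$ and $\zi$ has no H\"older continuous density. Then $\dim_H\Theta\le(2-s_0)^+$.
\end{theorem}

The bound does not depend on $N$. If exact overlaps are counted among the exceptions, we obtain the precise size of the exceptional set.

\begin{cor}\label{codim}
Let $N\ge3$. The set of all $t\in(0,1)\times\mr^{N-2}$ such that $\zi$ has no H\"older continuous density for some weights with $\max_ip_i<c$ has Hausdorff dimension $N-2$, that is, codimension one.
\end{cor}

Our last result allows a random discount factor.

\begin{theorem}\label{support}
Let $k\ge1$. For Lebesgue almost all $(m_1,\ldots,m_k)\in(-1,1)^k$ and every finitely supported $(M,Q)$ with $M\in\{m_1,\ldots,m_k\}$, the support of $\zi$ either has Hausdorff dimension less than one or is the closure of its interior.
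\end{theorem}

Peres and Solomyak \cite[Question 2.4]{PS} asked whether a self-similar set of positive measure can have empty interior. In the plane it can \cite{CJPPS}. By Theorem \ref{support}, on the line this is impossible for almost all contraction ratios, whatever the number of maps and their translations.

The main step of the proofs is Proposition \ref{drift}. It derives translation invariance from two different product structures of one measure. This idea comes from the high entropy method of Einsiedler and Katok \cite{EK}, and our use of shears is akin to the drift argument of Benoist and Quint \cite{BQ}. The analysis of entropy scale by scale follows Hochman \cite{Hoch}. Apart from standard facts about entropy and characteristic functions, the only result we quote without proof is Proposition \ref{flat}, due to Shmerkin.

Section 2 contains the proofs, Section 3 some examples, and Section 4 the questions that we leave open.

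\section{Proofs}

Logarithms are to base $2$. We write $H$ for entropy, $I$ for mutual information, $\|\cdot\|$ for total variation distance and $B(x,r)$ for a closed ball. We first state three auxiliary results and deduce the theorems from them.

\begin{lemma}\label{frost}
For every $c\in(0,1)$, every finitely supported $Q$ and every $\sigma<\min(1,s(c,Q))$, we have $\sup_x\mmp\{|\zi-x|\le r\}=O(r^\sigma)$ as $r\to0$.
\end{lemma}

Fix a smooth probability density $\varphi$ supported in $[-1,1]$, and put $\varphi_r=r^{-1}\varphi(\cdot/r)$ and $\psi_r=\varphi_r-\varphi_{2r}$. Suppose that $\sup_x|\me\psi_{2^{-b}}(x-\zi)|$ decays exponentially as $b\to\infty$. Then the functions $\me\varphi_{2^{-b}}(\cdot-\zi)$ converge uniformly at an exponential rate. Their Lipschitz constants are $O(4^b)$, so the limit is a H\"older continuous density of $\zi$.

Write $Q_k=q_{\xi_k}$ with independent indices $\xi_k$ of law $p$, so that $\zi$ is a random function of $t$. Gradients are taken with respect to $t$. For $R\subset\{1,\ldots,L\}$, let $Z^R$ be the sum of the terms $c^{k-1}Q_k$ with $k$ congruent modulo $L$ to an element of $R$. It is a perpetuity with discount factor $c^L$. We denote its exponent (\ref{defs}) by $s(R)$.

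\begin{lemma}\label{split}
There is a set $\cE_0\subset(0,1)$ of Hausdorff dimension zero with the following property. Let $c\notin\cE_0$ and $0<\sigma<\min(1,s(c,Q)-1)$. Then there are $L$, $R$ with $s(R)>1$, and $K\ge1$, such that $U=Z^R$ and $V=\zi-U$ satisfy
\begin{eqnarray}
\mmp\{|V-x|\le r\}&\le&Kr^\sigma,\label{V}\\
\int|\me\psi_r(z-U)|^2\,dz&\le&Kr^{2/K},\label{L2}\\
\mmp\{|U-x|\le r,\ |e\cdot\nabla U-y|\le r\}&\le&Kr^{1+1/K}\label{plane}
\end{eqnarray}
for all $r\in(0,1]$, all $x,y\in\mr$ and all unit vectors $e\in\mr^D$.
\end{lemma}

For the third result, let $\Omega\subset\mr^D$ be a closed cube and $\cA$ a finite alphabet. Let $\lambda:\Omega\to(0,1)$ and $d_w:\Omega\to\mr$, $w\in\cA$, be polynomials. Given independent letters $W_1,W_2,\ldots$ with a common law $p$, and given $(x,t)\in\mr\times\Omega$, put
\begin{equation}\label{chain}
U(t)=\sum_{j\ge1}\lambda(t)^{j-1}d_{W_j}(t),\qquad X_0=x,\qquad X_j=\frac{X_{j-1}-d_{W_j}(t)}{\lambda(t)}.
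\end{equation}
Thus $X_j$ is what remains of a capital $x$ after $j$ payments. The probability that $X_n$ stays bounded is at most about $\lambda(t)^n$. The proposition says, roughly, that the pairs $(x,t)$ for which much of this probability falls on a given small set form a set of dimension at most one.

\begin{assertion}\label{drift}
Let $K,K'\ge1$, $\eta=1/(20K(D+1))$ and $\eps=\eta/(10^5K^3D)$. There is an integer $n_0$ such that the following holds for all sufficiently large multiples $n$ of $n_0$ and all laws $p$.

Let $u,a$ be positive integers with $\eta u\le a\le2\eta u$. Let $B\subset[-K,K]$ meet at most $2^{(1-1/K)a}$ dyadic intervals of length $2^{-a}$. Let $E\subset\mr\times\Omega$ be a $2^{-u}$-separated set such that every $(x,t)\in E$ satisfies $2^{-u-2}\le\lambda(t)^n\le2^{-u+2}$ and
\begin{eqnarray}
\mmp\{X_n\in B\}&\ge&2^{-(1+\eps)u},\label{h1}\\
\mmp\{|U(t)-z|\le r\}&\le&K'r^{1-\eps},\label{h2}\\
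\mmp\{|U(t)-z|\le r,\ |e\cdot\nabla U(t)-y|\le r\}&\le&K'r^{1+1/K}\label{h3}
\end{eqnarray}
for all $r\ge2^{-u}$, all $y,z\in\mr$ and all unit vectors $e$. Then $\#E<2^{(1+1/K)u}$.
\end{assertion}

\begin{myproof}\emph{of Theorem \ref{joint}}.
Let $\cE_0$ be as in Lemma \ref{split}, and suppose that $\dim_H\Theta>\kappa>(2-s_0)^+$. Choose $0<\sigma<\min(1,s_0-1)$ with $\kappa+\sigma>1$. For each $t\in\Theta$ fix weights $p(t)$ as in the definition of $\Theta$.

Hausdorff dimension is countably stable. We may therefore assume that $\Theta$ lies in a closed cube $\Omega\subset(0,1)\times\mr^{N-2}$, and that Lemma \ref{split} holds with the same $L,R,K$ for all $t\in\Theta$. We may also assume that all weights are at least $1/K$, that $|U|\le K-2$ on $\Omega$, and that $\kappa+\sigma\ge1+3/K$. The variable $U$ has the form (\ref{chain}) with $\lambda=c^L$.

Take $\eta,\eps$ from Proposition \ref{drift} and put $\delta=\eps/10$. By Lemma \ref{frost} and countable stability, we may further assume that
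\begin{equation}\label{near}
\mmp\{|U(t)-x|\le r\}\le K''r^{1-\delta}\qquad(t\in\Theta,\ x\in\mr,\ r>0)
\end{equation}
for some $K''\ge K$. Let $n_0$ correspond to $K'=16K''$. In the rest of this proof, constants $C$ may depend on all these choices. Put $F^t_r(x)=\me\psi_r(x-U(t))$. By (\ref{near}),
\begin{equation}\label{Fbound}
|F^t_r|\le Cr^{-\delta}\qquad\text{and}\qquad|(F_r^t)'|\le Cr^{-1-\delta}.
\end{equation}

Write $\rho=2^{-b}$. Let $\Theta_b$ consist of those $t\in\Theta$ for which $|\me\psi_\rho(x-\zi)|>2\rho^\delta$ for some $x$. Each $t\in\Theta$ belongs to infinitely many $\Theta_b$. Since $\dim_H\Theta>\kappa$, there are arbitrarily large $b$ such that $\Theta_b$ contains at least $\rho^{-\kappa}$ points which are $\rho$-separated.

For such a point $t$ and the corresponding $x$ we have $|\me F^t_\rho(x-V)|>2\rho^\delta$. By (\ref{Fbound}), $|F^t_\rho(x-V)|\ge\rho^\delta$ with probability at least $\rho^{2\delta}/C$. By (\ref{V}), the set $\{|F^t_\rho|\ge\rho^\delta\}$ therefore contains $\rho^{2\delta-\sigma}/C$ points which are $\rho$-separated. Altogether we obtain a $\rho$-separated set of at least $2^{(1+2/K)b}$ pairs $(x,t)$ with
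\begin{equation}\label{bad}
|F^t_\rho(x)|\ge\rho^\delta.
\end{equation}

Put $a=\lceil\eta b\rceil$. Keep only those pairs for which $(t,p(t))$ lies in the most popular dyadic cube of side $2^{-3a}$, and let $t_0$ be one of the remaining parameters. Choose a multiple $n$ of $n_0$ such that $\lambda(t_0)^n$ is comparable to $2^{a-b}$, and put $u=\lfloor-n\log\lambda(t_0)\rfloor$. Then pass to a maximal $2^{-u}$-separated subset $E$. These reductions cost a factor of at most $C2^{7(D+1)a}$, so $\#E\ge2^{(1+1/K)u}$ for large $b$. We obtain a contradiction by checking the hypotheses of Proposition \ref{drift}. Those on $a$ and $\lambda(t)^n$ are clear.

The number $\rho(t)=\rho\lambda(t)^{-n}$ is comparable to $2^{-a}$. Define
$$B\ =\ \{y:|F^{t_0}_{\rho(t_0)}(y)|\ge\rho^{3\delta}/2\}\ \subset\ [-K,K].$$
By (\ref{Fbound}), each point of $B$ is the centre of an interval of length $2^{-a}\rho^{4\delta}/C$ on which $|F^{t_0}_{\rho(t_0)}|\ge\rho^{3\delta}/4$. Hence (\ref{L2}) shows that $B$ meets at most $C2^{(1-2/K)a}\rho^{-10\delta}\le2^{(1-1/K)a}$ dyadic intervals of length $2^{-a}$.

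Let $(x,t)\in E$. Conditioning on the first $n$ letters gives
$$F^t_\rho(x)\ =\ \lambda(t)^{-n}\,\me F^t_{\rho(t)}(X_n).$$
The integrand vanishes unless $|X_n|\le K$, an event of probability at most $C\lambda(t)^n\rho^{-\delta}$ by (\ref{near}). So (\ref{Fbound}) and (\ref{bad}) imply
$$\mmp\{|F^t_{\rho(t)}(X_n)|\ge\rho^{3\delta}\}\ \ge\ \lambda(t)^n\rho^{2\delta}/C\ \ge\ 2\cdot2^{-(1+\eps)u}.$$
The letters for $p(t)$ and $p(t_0)$ can be coupled so that $\me|U(t)-U(t_0)|\le C2^{-3a}$. Also $\rho(t)/\rho(t_0)=1+O(n2^{-3a})$. It follows that $|F^t_{\rho(t)}-F^{t_0}_{\rho(t_0)}|\le C2^{-a}\le\rho^{3\delta}/2$, so the last event implies $X_n\in B$.

Finally, replacing $p(t)$ by $p(t_0)$ changes the probability of a word of length $2n$ by a factor of at most $2$. Such a word determines $U$ and $\nabla U$ up to $o(2^{-u})$. Thus (\ref{h1})--(\ref{h3}) hold on $E$ with the common weights $p(t_0)$, and we have the required contradiction.
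\end{myproof}

\begin{myproof}\emph{of Theorem \ref{main} and Corollary \ref{codim}}.
The set in the second part of Theorem \ref{main} is contained in the union of $\cE_0$ and the projections of the sets $\Theta$ for $N=2,3,\ldots$ This gives the dimension bound. The union over $s_0=1+1/j$, $j\ge1$, is the null set $\cE$.

In the corollary, the parameters with $c\in\cE_0$ have dimension at most $N-2$. So do those with exact overlaps, as they lie on countably many algebraic hypersurfaces. For all other parameters, $\max_ip_i<c$ means $s(c,Q)>1$. By Theorem \ref{joint}, the exceptions among them have dimension at most $1\le N-2$.

For the lower bound, take equal weights, $q_3=1+c$ and $1/N<c<\sqrt2/N$. Then $\mmp\{Z_2=1+c\}\ge2/N^2>c^2$, whence $s(c,Q)<1$.
\end{myproof}

\begin{myproof}\emph{of Theorem \ref{support}}.
Discarding a null set, we may assume that $m_1,\ldots,m_k$ are algebraically independent and that the square of no nonconstant monomial in them belongs to $\cE$. Let $G$ be the semigroup generated by the maps $x\mapsto mx+q$, where $(m,q)$ is a value of $(M,Q)$. Put
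$$s_*\ =\ \inf\Big\{s>0:\sum_{g\in G}|g'|^s<\infty\Big\}.$$
Choose a basis of the span of the values of $Q$ over $\mathbb{Q}(m_1,\ldots,m_k)$ in which all their coordinates are integer polynomials in the $m_i$, of total degree at most $d$, say. Equality of two compositions of generators is then an identity between polynomials. Hence $s_*=f(|m_1|,\ldots,|m_k|)$ for some $f$ in a fixed countable family of measurable functions. Each of these satisfies $f(x_1^\alpha,\ldots,x_k^\alpha)=f(x_1,\ldots,x_k)/\alpha$, so $\{f=1\}$ is null. Discarding these sets as well, we have $s_*\ne1$.

The support is covered by its images under the compositions of $n$ generators. Its dimension is therefore at most $s_*$, which settles the case $s_*<1$.

Let $1<s<s_*$. There are monomials $\rho$ of arbitrarily large degree $n$ such that $G_\rho=\{g\in G:g'=\rho\}$ has at least $|\rho|^{-s}$ elements. Fix a generator $g_0$. The maps $g\circ g_0^{d}$, $g\in G_\rho$, have a common slope $c$, which is a monomial of degree $n+d$. They have no exact overlaps, because the coordinates of $g(0)$ have degree less than $n+d$. For large $n$ we have $\#G_\rho>1/|c|$. Apply Theorem \ref{main} to the compositions of two such maps, with discount factor $c^2$ and equal weights. It shows that the support of $\zi$ contains an interval. The images of this interval under $G$ are dense in the support.
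\end{myproof}

We turn to the auxiliary results, beginning with the main one. The idea is to choose a pair from $E$ at random. If $E$ is too large, the parameter remains random even when $X_j$ is known to the same precision. Different continuations of the word then shear the local joint law in different ways, and we show that this makes $X_j$ locally uniform. Local uniformity persists until time $n$, which is impossible when $X_n\in B$.

\bigskip
\begin{myproof}\emph{of Proposition \ref{drift}}.
Suppose that $\#E\ge2^{(1+1/K)u}$. We choose large integers $n_0,m,k$ in this order and then let $n\to\infty$. Constants $C$ depend only on $K$ and on the original family $(\Omega,\lambda,d_w)$.

Regard blocks of $n_0$ letters as new letters, and write $n,\cA,p,\lambda,d_w$ for the resulting objects. Then $\chi=u/n$ is of order $n_0$. At the parameters occurring in $E$, the number $\lambda^j$ is within a factor $4$ of $2^{-j\chi}$ for $j\le n$, and $|\nabla\lambda|\le C\chi2^{-\chi}$. For a word $w$ of length $l$ put
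$$\Phi_w(t,y)\ =\ \sum_{j=1}^l\lambda(t)^{j-1}d_{w_j}(t)+\lambda(t)^ly.$$
Then $X_j=\Phi_{W_{j+1}\ldots W_{j+l}}(t,X_{j+l})$. For bounded $y$, the derivatives of $\Phi_w$ of order at most two are bounded uniformly in $w$ and $n_0$. Put $\gamma=1/(8KD)$.
\smallskip

Step 1 (a random pair and a random word). Consider a dyadic interval of length $2^{-im}$, $1\le i\le a/m$, which meets $B$. Its parent is the dyadic interval of length $2^{-(i-1)m}$ containing it. Among the intervals of length $2^{-a}$ which meet $B$ and lie in the parent, it contains a certain proportion. Call it \emph{large} if this proportion is at least $2^{-(1-1/(2K))m}$. A parent has at most $2^{(1-1/(2K))m}$ large children.

Since $1-1/K\le(1-1/(2K))^2$, a point of $B$ lies in a non-large interval for at most $(1-1/(2K))a/m$ indices $i$. So it lies in a large one for at least $a/(3Km)$ indices. There are at most $2^{a/m}\le2^{\eps u}$ sets of indices. By the pigeonhole principle we find $B'\subset B$, $E'\subset E$ and a set $\cI$ of indices such that:
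\begin{itemize}
\item $\#\cI\ge\eta u/(3Km)$ and $\#E'\ge2^{-\eps u}\#E$;
\item each point of $B'$ lies in a large interval of length $2^{-im}$ for all $i\in\cI$;
\item $\mmp\{X_n\in B'\}\ge2^{-(1+2\eps)u}$ for all $(x,t)\in E'$.
\end{itemize}

From now on, $(X_0,T)$ is uniform on $E'$ and, given this pair, $W_1\ldots W_n$ has the law $p^{\otimes n}$ conditioned on $X_n\in B'$. In particular $|X_j|\le C$ for all $j\le n$.

Let $[T]_r$ be the dyadic cube of side $2^{-r}$ containing $T$. Let $[X]_r$ be the interval of the grid $\vartheta+2^{-r}\mathbb{Z}$ containing $X$. The shift $\vartheta$ will be chosen in Step 5; the earlier steps hold for any shift. Put
$$r_{j,i}\ =\ u+im-\lfloor j\chi\rfloor.$$
Thus the scale $2^{-r_{j,i}}$ at time $j$ corresponds to the scale $2^{-im}$ at time $n$. We write $r=r_{j,i}$ when $j$ and $i$ are fixed. The words \emph{on average} refer to the uniform average over $i\in\cI$ and $\sqrt n\le j\le n-\sqrt n$. In this range $r\to\infty$ uniformly.
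\smallskip

Step 2 (the next letter). Let $\cF_j=\sigma(X_0,T,W_1,\ldots,W_j)$. Let $\kappa_j$ be the relative entropy, with respect to $p$, of the law of $W_{j+1}$ given $\cF_j$. Given $\cF_j$, the letter $w=W_{j+1}$ satisfies $|d_w(T)-X_j|\le C2^{-\chi}$. By (\ref{h2}), such letters have $p$-mass at most $2^{-(1-2\eps)\chi}$ if $n_0$ is large. Together with the chain rule, this gives
\begin{equation}\label{KL}
\kappa_j\ge(1-2\eps)\chi\qquad\text{and}\qquad\sum_{j<n}\me\kappa_j\le(1+2\eps)n\chi.
\end{equation}
Let $N_j\in\cF_j$ be the event that
$$\mmp\big(|e\cdot\nabla d_{W_{j+1}}(T)-y|\le\chi^22^{-\chi}\,\big|\,\cF_j\big)>1/8$$
for some unit vector $e$ and some $y$. By (\ref{h3}), the letters which obey both this constraint and the previous one have $p$-mass at most $2^{-(1+1/(2K))\chi}$. On $N_j$, the log-sum inequality therefore gives
$$\kappa_j-(1-2\eps)\chi\ \ge\ \chi/(16K)-1\ \ge\ \chi/(20K).$$
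By (\ref{KL}) and Markov's inequality,
\begin{equation}\label{nondeg}
\mmp(N_j)\le80K\eps+o(1)\le\gamma/100\quad\text{on average.}
\end{equation}

Step 3 (local uniformity is rare). Fix $j$. Put $W^j=W_{j+1}\ldots W_n$ and
$$\cG_i\ =\ \sigma\big([X_j]_{r_{j,i}},[T]_{r_{j,i}+m+k}\big),\qquad i\ge0.$$
Thus $\cG_{i-1}=\sigma([X_j]_{r-m},[T]_{r+k})$. Let $h_{j,i}\in[0,m]$ be the entropy of the conditional law of $[X_j]_r$ given $\cG_{i-1}$. We claim that
\begin{equation}\label{rare}
\mmp\{h_{j,i}\ge(1-1/(4K))m\}\le\gamma/100\quad\text{on average.}
\end{equation}

On an atom of $\cG_0$, with $t$ any value of $T$ there, $\Phi_{W^j}(t,0)$ is confined to an interval of length $C2^{-(n-j)\chi}$. By (\ref{h2}), $W^j$ is confined to a set of words of product measure at most $2^{-(1-2\eps)(n-j)\chi}$. Conditional mutual information is a difference of two expected relative entropies, so (\ref{KL}) yields
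\begin{equation}\label{markov}
\sum_{i\ge1}I(W^j;\cG_i\,|\,\cG_{i-1})\le I(W^j;\cF_j\,|\,\cG_0)
\le\sum_{l=j}^{n-1}\big(\me\kappa_l-(1-2\eps)\chi\big)\le4\eps u.
\end{equation}

Let $i\in\cI$, and condition on $\cG_{i-1}$ and $W^j$. Up to an error $C2^{-r}$, the variable $X_j$ is then a fixed affine function of $X_n$, with slope comparable to $2^{im-r}$. Hence $X_n$ lies in one of at most $C$ parents, and thus in one of at most $C2^{(1-1/(2K))m}$ large intervals of length $2^{-im}$. Each of these leaves at most $C$ values for $[X_j]_r$.

On an atom of $\cG_{i-1}$ where $h_{j,i}\ge(1-1/(4K))m$, the mutual information of $W^j$ and $[X_j]_r$ is consequently at least $m/(4K)-C\ge m/(5K)$. By (\ref{markov}), the average in (\ref{rare}) is at most $20K\eps u/(m\#\cI)\le60K^2\eps/\eta\le\gamma/100$.
\smallskip

Step 4 (the parameter remains random). Fix $i$, write $r_j=r_{j,i}$, and put
$$G_j=H([X_j]_{r_j},[T]_{r_j}),\qquad\Lambda_j=H\big([T]_{r_{j-1}}\,\big|\,[X_j]_{r_j},[T]_{r_j}\big).$$
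Given $W_{j+1}$, $[X_{j+1}]_{r_{j+1}}$ and $[T]_{r_j}$, there are at most $C$ values of $[X_j]_{r_j}$. Since $I(W_{j+1};\cF_j)\le\me\kappa_j$, it follows that
$$G_j\ \le\ \me\kappa_j+G_{j+1}+\Lambda_{j+1}+C.$$
We have $G_0\ge(1+1/K-\eps)u-C$ and $G_n\le(D+1)a+C$. Summation and (\ref{KL}) give $\sum_{j=1}^n\Lambda_j\ge2n\chi/(3K)$ if $n_0$ is large.

Now put
$$\cC\ =\ ([X_j]_{r-k},[T]_r).$$
The entropy of the conditional law of $[T]_{r_{j-1}}$ given $\cC$ is at most $2D\chi$. Its expectation is at least $\Lambda_j$, hence at least $\chi/(2K)$ on average. So it is at least $\chi/(4K)$ with average probability at least $\gamma$. On every atom of $\cC$ where this happens,
\begin{equation}\label{spread}
\mmp\big(|T-t|>2^{-r-\chi}\,\big|\,\cC\big)\ge\gamma/2\qquad\text{for all }t\in\mr^D,
\end{equation}
since otherwise that entropy would be at most $C+\chi/(8K)$.
\smallskip

Step 5 (product structure). Let $\zeta$ be uniform on $[0,2^{-r}]$ and independent of everything else, and write $T^*=[T]_{r+k}$. For $v\in\mr^D$, let $g_\cC(v)$ be the total variation distance between the conditional law of
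$$(X_j+\zeta-v\cdot T,\ T^*)$$
given $\cC$ and the product of its marginals. We shall construct a random vector $v_*$ such that
\begin{equation}\label{product}
|v_*-\nabla d_{W_{j+1}}(T)|\le C\chi2^{-\chi},\qquad\me g_\cC(v_*)\le C2^{-k/2}\ \text{ on average.}
\end{equation}

Consider the event that $X_j$ is within $2^{-r+k/2}$ of an endpoint of $[X_j]_{r-k}$, or within $2^{-r+3k/2}$ of an endpoint of $[X_j]_{r-2k}$. By Fubini's theorem, we can fix $\vartheta\in[0,1]$ so that this \emph{boundary event} has average probability at most $4\cdot2^{-k/2}$.

Fix a time $j'$ and an index $i$. Put $r'=r_{j',i}$ and $A=[X_{j'}]_{r'+k}$, and let $\cW$ be the block of $4^k$ letters ending with $W_{j'}$. Put
$$\cC_l\ =\ \big([X_{j'}]_{r'-2k},\ [T]_{r_{j'-l,i}},\ \cW\big).$$
The numbers $H(A\,|\,\cC_l)$ lie in $[0,3k]$ and decrease with $l$. Also $r_{j'-l,i}+k\le r_{j'-l-k,i}$. Hence
$$\sum_{l=1}^{4^k}I\big(A;[T]_{r_{j'-l,i}+k}\,\big|\,\cC_l\big)\ \le\ \sum_{l=1}^{4^k}\big(H(A\,|\,\cC_l)-H(A\,|\,\cC_{l+k})\big)\ \le\ 3k^2.$$
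We can therefore fix $l\in[1,4^k]$ such that, with $j'=j+l$,
\begin{equation}\label{offdiag}
I(A;T^*\,|\,\cC_l)\le2^{-k}\quad\text{on average.}
\end{equation}

We transfer this from time $j'$ to time $j$. Let $w=W_{j+1}\ldots W_{j'}$ and let $x_*$ be the midpoint of $[X_j]_{r-k}$. Let $t_*$ be a possible value of $T$ in the cube $[T]_r$, chosen as a function of that cube. Define $y_*$ and $v_*$ by
$$\Phi_w(t_*,y_*)=x_*,\qquad v_*=\nabla_t\Phi_w(t_*,y_*).$$
Both are functions of $(\cC,\cW)$, and $|y_*-X_{j'}|\le C2^{-r'+k}$. The first part of (\ref{product}) follows from $\Phi_w=d_{w_1}+\lambda\Phi_{w_2\ldots w_l}$. Let $Y$ be the value of $\Phi_w(t_*,\cdot)$ at the midpoint of $A$. It is a function of $(A,\cC_l)$, and Taylor's formula gives
\begin{equation}\label{taylor}
|X_j-v_*\cdot(T-t_*)-Y|\le C2^{-r-k}.
\end{equation}
In particular $|X_j-Y|\le C2^{-r}$.

Call two variables \emph{almost independent} given a third if, on average, the law of the triple is within total variation distance $C2^{-k/2}$ of a law under which they are conditionally independent. Up to a change of $C$, this means that the expected distance between their conditional law and the product of its marginals is at most $C2^{-k/2}$ on average.

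By (\ref{offdiag}) and Pinsker's inequality, $A$ and $T^*$ are almost independent given $\cC_l$. Conditional independence survives if we replace $A$ by a function of $(A,\cC_l)$, or add such a function to the condition. So $Y$ and $T^*$ are almost independent given $(\cC_l,[Y]_{r-k})$. Outside the boundary events at times $j$ and $j'$,
$$[Y]_{r-k}=[X_j]_{r-k}\qquad\text{and}\qquad[X_{j'}]_{r'-2k}=[y_*]_{r'-2k}.$$
There $(\cC_l,[Y]_{r-k})$ thus agrees with an injective function of $(\cC,\cW)$. Hence $Y$ and $T^*$ are almost independent given $(\cC,\cW)$. After $\zeta$ is added, the error in (\ref{taylor}) costs only $C2^{-k}$ in total variation. So $X_j+\zeta-v_*\cdot T$ and $T^*$ are almost independent given $(\cC,\cW)$.

It remains to remove $\cW$ from the condition. For fixed $j$, the $\sigma$-fields generated by $\cC$ increase with $i$, and the one with index $i+2k$ determines $([X_j]_{r+k},T^*)$. By the chain rule,
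$$\sum_{i\in\cI}I\big(\cW;[X_j]_{r+k},T^*\,\big|\,\cC\big)\ \le\ 2kH(\cW)\ \le\ 2k4^k\log\#\cA.$$
Since $\#\cI\to\infty$, the conditional laws of $([X_j]_{r+k},T^*)$ given $(\cC,\cW)$ and given $\cC$ are at expected distance $o(1)$ on average. For $|v|\le C$, rounding $X_j$ and $T$ to precision $2^{-r-k}$ changes the law of $(X_j+\zeta-v\cdot T,T^*)$ by at most $C2^{-k}$. This proves (\ref{product}).
\smallskip

Step 6 (local uniformity is frequent). By Step 4, (\ref{nondeg}), (\ref{product}) and Markov's inequality, with average probability at least $\gamma/2$ the atom of $\cC$ satisfies (\ref{spread}) as well as
$$\mmp(N_j\,|\,\cC)\le1/8,\qquad\mmp\big(g_\cC(v_*)>2^{-k/4}\,\big|\,\cC\big)\le1/4.$$
Condition on such an atom. Let $\cV$ be the set of those values $v$ of $v_*$ for which $g_\cC(v)\le2^{-k/4}$. By the definition of $N_j$ and the first part of (\ref{product}), $v_*$ lies in any given slab of width $2^{-\chi}$ with probability at most $1/4$. So $\cV$ has width at least $2^{-\chi}$ in every direction. A $2^{-\chi-2}$-net $\cV_0\subset\cV$ has width at least $2^{-\chi-1}$ in every direction, and may be chosen with at most $C2^{D\chi}$ points.

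For a value $\tau$ of $T^*$, let $t_\tau$ be the centre of $\tau$, and let $\alpha_\tau$ be the law of $X_j+\zeta$ given $T^*=\tau$. Let $\beta_v$ be the law of $X_j+\zeta-v\cdot T$. Call $\tau$ \emph{good} if
$$\|\alpha_\tau*\delta_{-v\cdot t_\tau}-\beta_v\|\le2^{-k/8}\qquad\text{for all }v\in\cV_0.$$
For each $v\in\cV_0$, the left-hand side has mean at most $2^{-k/4}+C2^{-k}$. If $k$ is large, $T^*$ is therefore good with probability at least $1-\gamma/4$.

Let $\tau$ be good. By (\ref{spread}), there is a good $\tau'$ with $|t_\tau-t_{\tau'}|\ge2^{-r-\chi-1}$. We can then choose $v,v'\in\cV_0$ such that $\ell=(v-v')\cdot(t_\tau-t_{\tau'})$ satisfies $2^{-r-2\chi-2}\le\ell\le C2^{-r}$. The translates of $\alpha_\tau$ by $v\cdot(t_{\tau'}-t_\tau)$ and by $v'\cdot(t_{\tau'}-t_\tau)$ are both within $2\cdot2^{-k/8}$ of $\alpha_{\tau'}$. Hence
$$\|\alpha_\tau*\delta_\ell-\alpha_\tau\|\le4\cdot2^{-k/8}.$$
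Let $\ell'$ be the least multiple of $\ell$ with $\ell'\ge2^{-r}$, and let $\omega$ be the uniform law on $\{0,\ell',\ldots,(2^m-1)\ell'\}$. Then $\|\alpha_\tau*\omega-\alpha_\tau\|\le C2^{m+2\chi-k/8}$.

The conditional entropy $H([X]_r\,|\,[X]_{r-m})$ is a concave function of the law of $X$. It is uniformly continuous in total variation, with a modulus depending only on $m$. It is at least $m-C$ for every translate of $\omega$, hence for $\alpha_\tau*\omega$, and hence, with a larger $C$, for $\alpha_\tau$ if $k$ is large. Removing $\zeta$ changes it by at most $2$. Since $k\ge m$, we have shown that
$$\me(h_{j,i}\,|\,\cC,T^*=\tau)\ \ge\ m-C.$$
As $h_{j,i}\le m$ and $m$ is large, the event in (\ref{rare}) has conditional probability at least $1/2$. Its average probability is thus at least $\frac\gamma2\cdot\frac12\cdot\frac12$, which contradicts (\ref{rare}).
\end{myproof}

Under exponential separation, Lemma \ref{frost} is due to Shmerkin \cite{Sh19}. We need it for all $Q$, and shall derive it from his flattening theorem, which assumes no separation. For $q>1$ and a finite measure $\mu$, put
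$$S(\mu,r)\ =\ \sum_{J\in\cP_r}\mu(J)^q,$$
where $\cP_r$ is the partition into the intervals $[jr,(j+1)r)$. Let $\nu$ be the law of $\zi$. The limit $\tau(q)=\lim_{r\to0}\log S(\nu,r)/\log r$ exists and is concave in $q$.

\begin{assertion}\label{flat}{\rm(\cite{Sh19}, Theorem 5.1, for a single self-similar measure)}
Suppose that $\tau$ is differentiable at $q>1$ and $\tau(q)<q-1$. For every $\sigma>0$ there is $\eps>0$ such that, for all small $r$ and every probability measure $\pi$ on $[0,1]$ with $\sup_x\pi(B(x,r))\le r^\sigma$,
$$S(\pi*\nu,r)\le r^{\tau(q)+\eps}.$$
\end{assertion}

Adding a multiple of Lebesgue measure extends this to $\pi$ of total mass at most one. The next lemma takes the place of separation. Decompositions into pairs are used in \cite{Var,KK1,OAI}, and sums of randomly shifted copies appear, on the Fourier side, in \cite{CFMZ}.

\begin{lemma}\label{window}
For every $a>0$ there is $\eta>0$ such that the following holds for large $n$. Let $A$ be any random variable with values in the support of $Z_n$ and $H(A\,|\,\cP_{c^n}(A))\ge an$. Then there are powers of two $u',u$ with $uc^{2n}\le u'\le u\le c^n$ and
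$$H\big(\cP_{u'}(A)\,\big|\,\cP_u(A)\big)\ge\eta n.$$
\end{lemma}

\begin{myproof}
Here constants $C$ depend only on $c$ and $N$. Let $\mu$ be the law of $A$, let $h$ be the binary entropy function, and put
$$e_k\ =\ \me\log\frac{\mu(B(A,c^{k-1}))}{\mu(B(A,c^k))}.$$
Then $\sum_{k>n}e_k\ge an$. If $\mu_i$ are the masses of the consecutive cells of $\cP_{c^k/2}$, then
$$e_k\ \le\ \sum_{2\le|i-j|\le C}\mu_i\log\Big(1+\frac{\mu_j}{\mu_i}\Big)\ =\ \sum_{2\le j-i\le C}(\mu_i+\mu_j)\,h\Big(\frac{\mu_i}{\mu_i+\mu_j}\Big).$$
The pairs in the last sum can be divided into $C$ families, each consisting of disjoint pairs. For $k>n$, choose a family whose contribution $g_k$ is at least $e_k/C$. For $k\le n$, choose the empty family and put $g_k=0$. Let $\bar g_k=n^{-1}\sum_{j=0}^{n-1}g_{k-j}$. Then $\sum_k\bar g_k\ge an/C$.

As in \cite{Var}, put $H_r(Y)=\int_0^1H(\lfloor Y/r+x\rfloor)\,dx$. Let $r_k$ be the largest power of two not exceeding $c^k/2$, and let
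$$\Delta_k(Y)\ =\ H_{r_k}(Y)-H_{2^br_k}(Y),$$
where the integer $b$ is large in terms of $c$. This is an average of conditional entropies. It is nonnegative, translation invariant and concave in the law of $Y$, and $\sum_k\Delta_k(Y)\le CH(Y)$. If $Y$ lies in the two cells of a chosen pair at level $k$ with probabilities $\pi$ and $1-\pi$, then $\Delta_k(Y)\ge h(\pi)/2$. Indeed, the fine partition always separates the two cells, and for at least half of its shifts the coarse partition does not cut their convex hull. In particular $\Delta_k(A)\ge g_k/2$.

On a chosen pair, the conditional law of $A$ is $(1-\pi)\nu_0+\pi\nu_1$, where $\pi\le1/2$ and $\nu_0,\nu_1$ live on the two cells. Write it as
$$\sqrt\pi\,\big((1-\sqrt\pi)\nu_0+\sqrt\pi\,\nu_1\big)+(1-\sqrt\pi)\,\nu_0,$$
and call the first component \emph{active}. Note that $\sqrt\pi\,h(\sqrt\pi)\ge h(\pi)/4$ and $\pi\le h(\pi)$.

Let $A_1,\ldots,A_J$ be copies of $A$ and let $j_1,\ldots,j_J$ be uniform on $\{0,\ldots,n-1\}$, all independent. Put $Y=\sum_ic^{j_i}A_i$. Given the $j_i$, this is a sum $\sum_{l<2n}c^ly_l$ in which each $y_l$ is a sum of at most $J$ values of $Q$. So its conditional entropy is at most $2nN\log(J+1)$.

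Fix $k$, and decompose $A_i$ as above at level $k-j_i$. By Jensen's inequality, each summand is active with probability at most $\sqrt{\bar g_k}$. If exactly one is active, condition on its component and on the values of all the others. By concavity, the expectation of $\Delta_k(Y)$ over the $j_i$ is at least
$$J\big(1-\sqrt{\bar g_k}\,\big)^{J-1}\,\bar g_k/8.$$
If $\bar g_k\le1/(4J^2)$ for all $k$, summation over $k$ gives $Jan\le Cn\log(J+1)$. We fix $J$ so large that this is false. Then the numbers $g_k$ sum to at least $n/(4J^2)$ over some $n$ consecutive indices, which we may take to exceed $n$. Since $\Delta_k(A)\ge g_k/2$ and $|H_r(A)-H(\cP_r(A))|\le1$, the assertion follows with $\eta=1/(CJ^2)$.
\end{myproof}

\begin{myproof}\emph{of Lemma \ref{frost}}.
Write $s=s(c,Q)$. It suffices to show that $\tau(q)\ge(q-1)\min(1,s)$ at every point of differentiability $q>1$, for we may then let $q\to\infty$. Suppose that this fails at $q$, and write $\tau=\tau(q)$.

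For a set $F$ of strings of $m$ payments, let $\mu_F=\mmp\{(Q_1,\ldots,Q_m)\in F,\ Z_m\in\cdot\}$ and $S(F)=S(\mu_F,c^m)$. If $F$ contains all strings, then $\mu_F$ is the law $\mu_m$ of $Z_m$, and $S(F)=c^{m(\tau+o(1))}$. Concatenation satisfies
\begin{equation}\label{submult}
S(FF')\le C\,S(F)S(F').
\end{equation}
To see this, split $\mu_F$ along $\cP_{c^m}$. The resulting parts of $\mu_{FF'}$ have bounded overlap, and Minkowski's inequality applies to each.

Choose $J\in\cP_{c^l}$ with probability proportional to $\mu_l(J)^q$, and then a string of length $l$ conditioned on $Z_l\in J$. Call its law $P_l$. By Jensen's inequality, $S(G)\ge P_l(G)^qS(\mu_l,c^l)$ for every set $G$ of such strings. Let $P^*$ be a limit point, as $l\to\infty$, of the averages of the shifts of $P_l$. It is a stationary law on infinite strings. We claim that, for fixed $\eps>0$ and sets $F_m$ of strings of lengths $m\to\infty$,
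\begin{equation}\label{principle}
S(F_m)\le c^{m(\tau+\eps)}\quad\text{implies}\quad P^*(F_m)\to0.
\end{equation}
Suppose that $P^*(F_m)>3\rho$. For infinitely many $l$, the strings of length $l$ can be cut into consecutive $m$-blocks, with a suitable offset, so that the set $G$ of strings having at least $\rho l/m$ blocks in $F_m$ satisfies $P_l(G)\ge\rho$. Summing over the positions of these blocks and using (\ref{submult}), we get
$$\rho^qc^{l(\tau+o_l(1))}\ \le\ S(G)\ \le\ C_m\,(2^qC)^{l/m}\,c^{l(\tau+\eps\rho-o_m(1))}.$$
For large $m$ this fails as $l\to\infty$, which proves (\ref{principle}).

Let $A$ be the value of $Z_n$ under $P^*$, and fix $a>0$ with $2^{2aq}c^{s(q-1)}<c^\tau$. Then $H(A\,|\,\cP_{c^n}(A))\ge an$ for large $n$. Otherwise, consider the set $F$ of strings whose value has conditional $P^*$-probability at least $2^{-2an}$ within its cell. It satisfies $P^*(F)\ge1/2$ and
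$$S(F)\ \le\ 2^{2aqn}\sum_x\mmp\{Z_n=x\}^q\ \le\ 2^{2aqn}c^{ns(q-1)},$$
contrary to (\ref{principle}).

Take $u,u',\eta$ from Lemma \ref{window}. By Gibbs' inequality, the variable
$$\log\big(\mu_n(\cP_u(A))/\mu_n(\cP_{u'}(A))\big)\in[0,Cn]$$
has $P^*$-mean at least $\eta n$. So the set $F$ of strings on which it is at least $\eta n/2$ has $P^*(F)\ge2\rho$, with $\rho>0$ independent of $n$. Let $m=ln$ be the largest multiple of $n$ with $c^m\ge u$. Let $G$ be the set of strings of length $m$ in which at least $\rho l$ of the $l$ consecutive $n$-blocks belong to $F$. By stationarity, $P^*(G)\ge\rho$. We claim that
\begin{equation}\label{fine}
\mu_G(B(x,c^{5m}))\ \le\ c^{\sigma'm}\,\mu_m(B(x,3c^m))\qquad(x\in\mr)
\end{equation}
for large $n$, with $\sigma'>0$ independent of $n$.

Write $Z_m=\sum_{i<l}c^{in}A^{(i)}$, where $A^{(i)}$ is the value of the $i$th block. Each string in $G$ has blocks from $F$ at a set $\Gamma$ of at least $\rho l/3$ positions which are congruent modulo $3$. Fix $\Gamma$, the blocks outside $\Gamma$, and the cells $\cP_u(A^{(i)})$ for $i\in\Gamma$. If one string with these data has $Z_m\in B(x,c^{5m})$, then all have $Z_m\in B(x,3c^m)$.

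Now reveal the blocks in $\Gamma$ in increasing order. The requirement $Z_m\in B(x,c^{5m})$ determines the next value $A^{(i)}$ up to $2c^{4m+n}+2uc^{3n}\le u'$. So it confines this value to two cells of $\cP_{u'}$. By the definition of $F$, the conditional probability that the block belongs to $F$ and meets this requirement is at most $2^{1-\eta n/2}$. Summing over the data, we obtain (\ref{fine}) with the factor $2^l(2^{1-\eta n/2})^{\rho l/3}\le c^{\sigma'm}$.

For $J\in\cP_{c^m}$, let $9J$ be the concentric interval of nine times the length. Divide the restriction of $\mu_G$ to $J$ by $\mu_m(9J)$ and rescale it to $[0,1]$. By (\ref{fine}), Proposition \ref{flat} applies to this measure with $r=c^{4m}$. Let $G'$ be the set of strings of length $5m$ which begin with a string in $G$. As in (\ref{submult}), we obtain
$$S(G')\ \le\ Cc^{4m(\tau+\eps)}\sum_J\mu_m(9J)^q\ \le\ c^{5m(\tau+\eps/2)},$$
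with $\eps>0$ independent of $n$. Since $P^*(G')\ge\rho$ and $m\ge n$, this contradicts (\ref{principle}).
\end{myproof}

\begin{myproof}\emph{of Lemma \ref{split}}.
Step 1 (the set $\cE_0$). We first show that, for all $\lambda\in(0,1)$ outside a set of dimension zero, there is $\delta>0$ with
\begin{equation}\label{EK}
\#\{k\ge0:{\rm dist}((\alpha+\beta k)\lambda^k,\mathbb{Z})\ge\delta\}\ \ge\ \delta\log(|\alpha|+|\beta|)
\end{equation}
whenever $|\alpha|+|\beta|$ is large. We then let $\cE_0$ consist of all $c$ for which some power $c^L$ is exceptional. The argument is that of Erd\H{o}s \cite{Erd} and Kahane \cite{Kah}, with an additional linear factor.

Restrict $\theta=1/\lambda$ to an interval $[\theta_1,\theta_2]\subset(1,\infty)$, and fix $\rho>0$ small in terms of $\theta_2$. Let $E_{n,\delta}$ be the set of $\theta$ for which some sequence $u_k=(\alpha+\beta k)\theta^k$, $0\le k\le n$, with $1\le|\alpha|+|\beta|\le2\theta_2$, is within $\rho$ of $\mathbb{Z}$ at all but $\delta n$ indices.

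The difference of two such sequences, with parameters $\theta$ and $\theta'$, satisfies a monic linear recurrence of order four with bounded coefficients. Thus four consecutive nearest integers to $u_k$ leave boundedly many choices for the next one. They leave only one choice if none of the five indices is exceptional. So there are $O(2^{\omega(\delta)n})$ sequences of nearest integers, where $\omega(\delta)\to0$ as $\delta\to0$.

Suppose that two sequences have the same nearest integers, and put $\Delta=\theta-\theta'$. Then
$$u_{k+2}-2\theta'u_{k+1}+\theta'^2u_k\ =\ \theta^k\big(\Delta^2(\alpha+\beta k)+2\theta\Delta\beta\big)$$
is bounded. Taking $k=n-3$ and $k=n-2$ gives first $\Delta^2\beta=O(\theta^{-n})$ and then $\Delta^3\alpha=O(n\theta^{-n})$. Hence $|\Delta|^3=O(n\theta_1^{-n})$. It follows that $\bigcap_\delta\limsup_nE_{n,\delta}$ has dimension zero.

For $\theta$ outside this set and large $|\alpha|+|\beta|$, let $n$ be the first index with $(|\alpha+\beta n|+|\beta|)\lambda^n\le2\theta_2$. This quantity decreases by a factor of at most $2\theta_2$ in each step. So it is at least $1$ at the index $n$, and $n\ge\log(|\alpha|+|\beta|)/C$. Reversing the order of the indices $0,\ldots,n$ gives (\ref{EK}).
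\smallskip

Step 2 (the splitting). The exponent $s(R)$ is increasing and subadditive in $R$. It is at most $C/L$ for singletons and equals $s(c,Q)$ for the full set. Take $L$ large. Let $R'=\{1,\ldots,l-1\}$ be the shortest initial segment with $s(R')>1$, and put $R=R'\cup\{l\}$. Then $1<s(R)\le1+2C/L$, so the complement of $R$ has exponent greater than $\sigma$. Now (\ref{V}) follows from Lemma \ref{frost}.

Write $e=(\dot c,\dot q_3,\ldots,\dot q_N)$ and $\dot q_1=\dot q_2=0$. For $z\in\mr^2$, the payment $Q_{j+1}=q_i$ contributes $c^j(\alpha_i+\beta_ij)$ to $z_1\zi+z_2\,e\cdot\nabla\zi$, where
$$\alpha_i=z_1q_i+z_2\dot q_i,\qquad\beta_i=z_2q_i\dot c/c.$$
We have $\alpha_1=\beta_1=0$, $\alpha_2=z_1$, $\beta_2=z_2\dot c/c$ and $\alpha_i-q_i\alpha_2=z_2\dot q_i$. Thus $|\alpha_i|+|\beta_i|\ge|z|/C$ for some $i$. By (\ref{EK}) with $\lambda=c^L$, the characteristic function of $(Z^{\{l\}},e\cdot\nabla Z^{\{l\}})$ is $O(|z|^{-\delta})$ for some $\delta\in(0,1)$, uniformly in $e$.

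For a law $\mu$ on $\mr^d$, the integral of $|\widehat\mu|^2$ over $|z|\le\varrho$ is at most $C\varrho^d\sup_x\mu(B(x,1/\varrho))$. Apply this and Lemma \ref{frost} to $Z^{R'}$ and to $(Z^{R'},e\cdot\nabla Z^{R'})$. Let $\phi_1$ and $\phi_2$ be the characteristic functions of $U$ and of $J=(U,e\cdot\nabla U)$. We obtain
$$\int_{\varrho\le|z|\le2\varrho}|\phi_d(z)|^2\,dz\ \le\ C\varrho^{d-1-\delta}\qquad(d=1,2,\ \varrho\ge1).$$
Since $|\widehat\psi_r(z)|\le C\min(1,r|z|)$, the case $d=1$ gives (\ref{L2}). For an independent copy $J'$ of $J$, the case $d=2$ and Esseen's concentration inequality give
\begin{equation}\label{collision}
\mmp\{|J-J'|\le r\}\le Cr^{1+\delta}.
\end{equation}

Step 3 (proof of (\ref{plane})). Write $U$ in the form (\ref{chain}), and group its letters into independent blocks $w_1,w_2,\ldots$ of a large length $b$. Then
$$J=\sum_{i\ge1}\Lambda^{i-1}J_{w_i},\qquad\Lambda=\begin{pmatrix}\lambda&0\\e\cdot\nabla\lambda&\lambda\end{pmatrix}^{b},$$
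where $J_w$ is the contribution of a block $w$ in the first position. Choose $\varrho=Cb\lambda^b$ so that $|\Lambda y|\le\varrho$ whenever $|y|\le1+\sup|J|$. Let $f(w)$ be the probability of the set of blocks $w'$ with $|J_{w'}-J_w|\le2\varrho$. By (\ref{collision}), we can fix $b$ so that $\me f(w_1)\le\lambda^{b(1+\delta/2)}$ for all $e$.

Fix $z\in\mr^2$. Let $F$ be the event that $w_1,\ldots,w_n$ have a continuation for which $|J-z|\le\lambda^{bn}/(Cbn)$. Here $C$ is so large that this implies $|\Lambda^{-i}(J-z)|\le1$ for all $i\le n$. On $F$, each $J_{w_i}$, $i\le n$, lies in a ball of radius $\varrho$ determined by $z$ and the earlier blocks. For the blocks in such a ball, $f$ is at least their total probability. Hence $\me\,{\bf 1}_F\prod_{i\le n}f(w_i)^{-1}\le1$. By H\"older's inequality, for every $\vartheta>0$,
$$\mmp(F)^{1+\vartheta}\ \le\ \me\,{\bf 1}_F\prod_{i\le n}f(w_i)^\vartheta\ =\ \big(\me f(w_1)^\vartheta\big)^n\,\mmp'(F),$$
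where under $\mmp'$ the blocks are independent with weights tilted by $f^\vartheta$.

If $\vartheta<1$ is small enough, the exponent (\ref{defs}) of $U$ under $\mmp'$ still exceeds one. Since $F$ implies $|U-z_1|\le C\lambda^{bn}$, Lemma \ref{frost} gives $\mmp'(F)\le\lambda^{bn(1-o(1))}$. This is uniform in $z$, and also in $e$, because only finitely many functions $f$ occur. Therefore
$$\mmp(F)^{1+\vartheta}\le\lambda^{bn(1+\vartheta+\vartheta\delta/2-o(1))},$$
which proves (\ref{plane}) for large $K$.
\end{myproof}

\section{Examples}

We start with the two-point payments discussed in \cite{AIR}.

\begin{example}\rm
Let $Q=\pm1$ with probabilities $p$ and $1-p$, where $1/2\le p<1$. For transcendental $c$ we have $s(c,Q)=\log p/\log c$. Thus, for $c_0>p$, the set of $c\ge c_0$ without a H\"older continuous density has Hausdorff dimension at most
$$\Big(2-\frac{\log p}{\log c_0}\Big)^+.$$
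The bound is less than one for every $c_0>p$ and reaches zero at $c_0=\sqrt p$, where the convolution argument of \cite{Sh19} takes over. For $c<p$ there is no bounded density.
\end{example}

The next example uses the uniformity in $Q$.

\begin{example}\rm
Let $c\in(1/4,1/2)\setminus\cE$, and let $C_c$ be the Cantor set of all sums $\sum_{k\ge0}b_kc^k$ with $b_k\in\{0,1\}$. Take $Q=b+xb'$ with independent fair bits $b,b'$. If $x\notin\mathbb{Q}(c)$, there are no exact overlaps and $s(c,Q)=\log4/\log(1/c)>1$. Hence $C_c+xC_c$ contains an interval for \emph{all but countably many} $x$. Exceptions do occur: if $c<1/3$, then $C_c+cC_c$ has dimension at most $\log3/\log(1/c)<1$.

The question whether such sums contain intervals goes back to Palis. Moreira and Yoccoz \cite{MY} answered it for generic nonlinear Cantor sets, and Takahashi \cite{Tak} produced intervals by perturbing homogeneous ones.
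\end{example}

The last two examples concern the restrictions in Theorem \ref{main}.

\begin{example}\label{nonempty}\rm
Let $c=1/3$ and $Q=b+xb'$, where $(b,b')$ is uniform on $\{0,1,2\}^2\setminus\{(1,1)\}$. For irrational $x$ we have $s(c,Q)=\log8/\log3>1$. Nevertheless, Simon and V\'ag\'o \cite{SV} showed that $\zi$ is singular for a residual set of $x$. So $1/3$ belongs to $\cE$.
\end{example}

\begin{example}\label{critical}\rm
Let $c=1/2$. If $Q$ is a fair bit, then $\zi$ is uniform, with a discontinuous density. If $Q$ is the sum of two independent fair bits, the density is triangular and hence Lipschitz. In both cases $s(c,Q)=1$.
\end{example}

\section{Concluding remarks}

For $c\notin\cE$, the exponent $s(c,Q)$ decides whether $\zi$ has a continuous density, except when it equals one. We have not treated that case. We also do not know whether $\cE$ can be taken to have dimension zero. The bound $2-s_0$ arises because Proposition \ref{drift} leaves room for a one-dimensional set of pairs $(x,t)$, of which the variable $x$ is known to use only $s_0-1$. The method gives no information about a specified discount factor, such as $c=2/3$.

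Theorem \ref{support} suggests that Theorem \ref{main} has an analogue for random $M$. Our proof uses the convolution structure and the counting in Lemma \ref{window}, both of which depend on $M$ being constant. Payments with infinite support also remain open. Although the bound in Theorem \ref{joint} does not involve $N$, Step 4 of the proof of Proposition \ref{drift} needs a parameter space of finite dimension.

\end{document}
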